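\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Definable amenability and fields in groups of finite dp-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{{\mathbb Q}_p}
\newcommand{\z}{\mathbb Z}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\dpr}{dp}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a group of finite dp-rank is not definably amenable, then the Shelah expansion of some model of its theory interprets a nontrivially valued field. No field, topology or geometric hypothesis is assumed. Conversely, $SL(2)$ over a nontrivially valued field is never definably amenable. In particular, every counterexample of finite dp-rank to Newelski's Ellis group conjecture gives rise to a valued field. The proof uses proximal flows to find a subgroup conjugate to a proper subgroup of itself, and then builds the field from this contraction.
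\end{abstract}

\section{Introduction and preliminaries}

Much of stable group theory survives for definably amenable groups in $NIP$ theories \cite{HP,CS}. Our picture of the remaining groups comes largely from examples, beginning with $SL(2,\R)$ in \cite{GPP} and $SL(2,\Q)$ in the work of Penazzi, Pillay and Yao \cite{PPY}. In both, the failure of amenability is visible on the projective line, and the dynamics is analysed through the Borel subgroup, that is, through the action of the multiplicative group of a field on its additive group. One would like to know whether the field is an accident of these examples. We show that in finite dp-rank it is not: a field can be recovered from the mere absence of an invariant measure.

Here are the main results. The theory $T$ has $NIP$, $G$ is a definable group of finite dp-rank, and $M^{\Sh}$ is the expansion of $M$ by all externally definable sets.

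\begin{itemize}
\item If $G$ is not definably amenable, then for some $M\models T$ there are an externally definable subgroup $W\leq G(M)$ and $t\in G(M)$ with $tWt^{-1}\subsetneq W$. See Theorem \ref{contraction}.

\item Whenever such $W$ and $t$ exist, the Shelah expansion of some model interprets an unstable field of finite dp-rank. The field comes from the action of an abelian subgroup of $G$ on an abelian section of $G$. See Theorem \ref{field}.

\item Some $M^{\Sh}$, with $M\models T$, interprets a non definably amenable group of finite dp-rank if and only if some $M^{\Sh}$ interprets a nontrivially valued henselian field of finite dp-rank. See Theorem \ref{equivalence}.
\end{itemize}

We compare this with earlier work. Non-amenability has been traced to isotropic semisimple quotients for groups in $o$-minimal expansions of fields \cite{CP} and in $p$-adically closed fields \cite{PYZ,YZ}. The Ellis groups in these settings are computed in \cite{YZ}, and Zhang \cite{Zhang} has answered the questions of \cite{PPY} on proximal flows. In those structure theorems the field is given in advance. For abstract $NIP$ groups, definable amenability has been characterized by the triviality of minimal proximal flows \cite{KP} and by the existence of $f$-generic types \cite{Stonestrom}. The latter paper also shows that dp-minimal groups are definably amenable. These results do not produce a field. Zilber's field theorem and its extensions to finite-dimensional theories \cite{Wagner,Invitti} do produce one, but they start from an action on an abelian group and use a dimension which is additive in fibrations. Dp-rank need not be additive in that sense, and most of our work goes into finding the action. We do not prove that $G$ itself has a section $PSL(2,K)$; see Question \ref{questions}.

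Several ideas are borrowed. Lemma \ref{hyperspace} uses the proximal quasifactor of Ellis, Glasner and Shapiro \cite{EGS}. The topology of Section 2.3 is modelled on Johnson's infinitesimals \cite{JohnsonI}, and its uniform definability uses the domination argument of \cite{ABKKW}. Intersecting conjugates along a cyclic group comes from Willis's theory of totally disconnected groups \cite{Willis}. Rescaling small elements by a contraction is familiar from groups of germs \cite{Nakai}.

Section 2 constructs a definable substitute for the projective line, and open subgroups attached to it. Section 3 proves the first two results above. Section 4 contains the equivalence, a consequence for Newelski's conjecture, and some questions.

\subsection{Topological dynamics}

We follow \cite{Glasner}. Groups are discrete, and a $G$-flow is a nonempty compact Hausdorff space on which $G$ acts by homeomorphisms. The semigroup $\beta G$ acts on each flow by $px=\lim_{g\to p}gx$. If $I$ is a minimal left ideal of $\beta G$, then each $Ix$ is a minimal subflow, $I$ contains an idempotent $u$, and $uI$ is a group with identity $u$. Subflows, factors and finite products of proximal flows are proximal. We write $\Prob(X)$ for the flow of regular Borel probability measures on $X$.

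\begin{Fact}[{\cite[Chapters II and III]{Glasner}}]\label{prox}
(i) In a minimal proximal flow, every finite set can be translated into every nonempty open set, and an idempotent $u$ as above acts as a constant map.

(ii) For every flow $X$, the flow $\Prob(X)$ has a minimal proximal subflow.
\end{Fact}

A \emph{VC family} is a family of sets whose Boolean independent subfamilies have bounded size. By the Sauer--Shelah lemma, the number of atoms determined by $n$ members of such a family is bounded by a polynomial in $n$. A \emph{VC flow} is a zero-dimensional flow in which the translates of each clopen set form a VC family. This class is closed under subflows, finite products and zero-dimensional factors. A VC flow is \emph{finitely generated} if its clopen algebra is generated by the translates of finitely many sets.

\begin{Fact}[{Bays, Kaplan, Simon \cite[Theorem 3.4]{BKS}}]\label{compress}
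Let $Y\subseteq 2^J$ be nonempty, closed and of finite VC-dimension. There are $y\in Y$ and $k<\omega$ such that the sets $\{y'\in Y:y'|_{J_0}=y|_{J_0}\}$, for $J_0\subseteq J$ of size at most $k$, form a neighbourhood basis at $y$.
\end{Fact}

We also use Szemer\'edi's theorem \cite{Sz}: given $\varepsilon>0$ and $l$, for large $n$ every subset of $\{0,\dots,n-1\}$ of size at least $\varepsilon n$ contains an arithmetic progression of length $l$.

\subsection{Model theory}

Our reference is \cite{Simon}. Throughout, $T$ is a complete $NIP$ theory and $G$ is a $\emptyset$-definable group. ``Definable'' allows parameters and imaginaries. The group $G$ is \emph{definably amenable} if its definable subsets carry a left invariant finitely additive probability measure. This does not depend on the model. For $X\subseteq G$ we put $X^g=gXg^{-1}$.

Recall that $\dpr(X)\geq n$ if there are formulas $\varphi_1,\dots,\varphi_n$ with the following property. For every $l$ there are parameters $b_{ij}$, for $1\leq i\leq n$ and $1\leq j\leq l$, such that for every $\eta:\{1,\dots,n\}\to\{1,\dots,l\}$ some point of $X$ satisfies $\varphi_i(x,b_{ij})$ exactly when $j=\eta(i)$. These finite patterns can be found in any model.

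\begin{Fact}[{\cite{KOU}, \cite[Chapter 4]{Simon}}]\label{rank}
For nonempty definable sets, $\dpr(X\times Y)=\dpr(X)+\dpr(Y)$ and $\dpr(X\cup Y)=\max(\dpr(X),\dpr(Y))$. Also $\dpr(X)=0$ if and only if $X$ is finite. If $f$ is definable then $\dpr(f(X))\leq\dpr(X)$, with equality if the fibres have bounded finite size.
\end{Fact}

By compactness, a relation $P$ on $M$ is externally definable if and only if there is one formula $\varphi(x,y)$ such that on every finite set $P$ agrees with an instance of $\varphi$. Hence directed unions and directed intersections of uniformly definable sets are externally definable. The Baldwin--Saxl lemma says that for a uniformly definable family of subgroups there is $k$ such that every finite intersection is a subintersection of at most $k$ terms. So arbitrary intersections from such a family are externally definable too.

\begin{Fact}[Shelah \cite{Shelah}]\label{shelah}
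Projections of externally definable sets are externally definable. Thus $M^{\Sh}$ has quantifier elimination and $NIP$.
\end{Fact}

An \emph{external expansion} of $T$ is the complete theory $T'$ of an expansion of a model of $T$ by externally definable relations. By the criterion above, every model of $T'$ is such an expansion. Fact \ref{shelah} shows that $T'$ has $NIP$, that sets definable in $T$ keep their dp-rank, and that an external expansion of $T'$ is an external expansion of $T$. We call a structure \emph{full} if all its externally definable sets are definable. Every $M^{\Sh}$ is full.

Finally, if $\nu$ is a Keisler measure over $M$ and $\varphi(x,y)$ is a formula, then $\nu(\varphi(x,b))$ can be approximated, uniformly in $b\in M$, by finite averages of types \cite[Proposition 7.11]{Simon}.

\section{The boundary and its building blocks}

Finite dp-rank is not used in this section until Proposition \ref{gap}.

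\subsection{Proximal VC flows}

A set $W$ \emph{cuts} $Q$ if $Q\cap W$ and $Q\setminus W$ are both nonempty.

\begin{Lemma}\label{cells}
Let $\mathcal W$ be a VC family on a nonempty set $Y$, and let $m\geq1$. There is a finite partition $\mathcal Q$ of $Y$ into nonempty Boolean combinations of members of $\mathcal W$ such that, given any $m$ members of $\mathcal W$, some cell of $\mathcal Q$ is cut by none of them.
\end{Lemma}
\begin{proof}
Otherwise we can repeatedly double the number of atoms by adding $m$ sets. Then $mn$ sets determine at least $2^n$ atoms for every $n$, contrary to the Sauer--Shelah lemma.
\end{proof}

\begin{Lemma}\label{contractible}
Let $Y$ be a finitely generated minimal proximal VC flow. There is a nonempty clopen $C\subseteq Y$ such that every nonempty open set contains a translate of $C$.
\end{Lemma}
\begin{proof}
The translates of the generators embed $Y$ in some $2^J$. By Fact \ref{compress}, there is an invariant VC family $\mathcal W$ of clopen sets which contains a neighbourhood basis at some point $y$. Take $\mathcal Q$ from Lemma \ref{cells}, with $m=1$. If $y\in W\in\mathcal W$, then by Fact \ref{prox}(i) some translate of $W$ meets every cell, and hence contains a cell. The neighbourhoods of $y$ are directed and $\mathcal Q$ is finite, so one cell $C$ can be translated into all of them. By minimality, every nonempty open set contains a translate of a neighbourhood of $y$.
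\end{proof}

The next lemma provides elements with prescribed attracting and repelling sets.

\begin{Lemma}\label{twosided}
Let $Y$ be as in Lemma \ref{contractible}, let $B,\Omega\subseteq Y$ be nonempty and open, and let $F\subseteq Y$ be finite. There are $s\in G$ and nonempty open sets $B'\subseteq B$ and $\Omega'\subseteq\Omega$ such that
\[
s(B'\cup F)\subseteq B',\qquad s^{-1}\Omega'\subseteq\Omega'.
\]
\end{Lemma}
\begin{proof}
First, given points $y,y'$ and nonempty open sets $U,U'$,
\begin{equation}\label{both}
\text{there is } k\in G \text{ with } ky\in U \text{ and } k^{-1}y'\in U'.
\end{equation}
Indeed, cover $Y$ by finitely many translates $eU'$, and choose $g$ with $gey\in U$ for all these $e$. One of them satisfies $g^{-1}y'\in eU'$, and we take $k=ge$.

Now fix $y\in Y$.

\noindent\emph{Claim.} There are nonempty clopen sets $Q,Q'$ such that for every finite $F_1\subseteq Y$ and every neighbourhood $U$ of $y$, some $w\in G$ satisfies $w(F_1\cup Q)\subseteq U$ and $w^{-1}Q'\subseteq U$.

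\noindent\emph{Proof of claim.} Take $C$ from Lemma \ref{contractible} and a finite $E$ with $EC=Y$. Apply Lemma \ref{cells} to the translates of $C$, with $m=|E|$, to get $\mathcal Q$. Given $F_1$ and $U$, enlarge $F_1$ so that it meets every cell, and choose $c$ with $cC\subseteq U$. Choose $g$ with $gec^{-1}F_1\subseteq cC$ for all $e\in E$. The sets $geC$ cover $Y$, so one of them contains a cell $Q'$. For this $e$ put $w=gec^{-1}$. Then $w^{-1}Q'\subseteq cC$. Also $w^{-1}cC$ contains $F_1$, so it contains a cell $Q$. Since the pairs $(F_1,U)$ are directed, one pair $(Q,Q')$ works for all of them. This proves the claim.

By (\ref{both}), choose $h$ with $hy\in\Omega$ and $h^{-1}B\cap Q\neq\emptyset$. Then choose $k$ with $ky\in h^{-1}B\cap Q$ and $k^{-1}y\in Q'$. Put $B'=B\cap hQ$ and $\Omega'=\Omega\cap hkQ'$. These contain $hky$ and $hy$ respectively, so $y$ has a neighbourhood $U$ with $hkU\subseteq B'$ and $hU\subseteq\Omega'$. Take $w$ from the claim for $h^{-1}F$ and $U$. Then $s=hkwh^{-1}$ is as required.
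\end{proof}

\subsection{A definable boundary}

Proximal flows of measures need not be zero-dimensional. Shelah's theorem lets us replace them by VC flows.

\begin{Lemma}\label{hyperspace}
Let $M$ be a full $NIP$ structure, let $G=G(M)$ act definably on a definable set $Z$, and let $\mathcal M$ be a subflow of $S_Z(M)$. There are a minimal proximal VC flow $X$ and a continuous $G$-map $X\to\Prob(\mathcal M)$.
\end{Lemma}
\begin{proof}
Let $X_0\subseteq\Prob(\mathcal M)$ be minimal and proximal, and fix $\nu\in X_0$. For definable $A\subseteq Z$, the function $g\mapsto(g\nu)(A)$ is a uniform limit of averages of characteristic functions of sets $\{g:A\in gp\}$, with $p\in S_Z(M)$. These sets are definable, as $M$ is full. So $g\mapsto g\nu$ extends to a continuous $G$-map $\pi:S\to X_0$, where $S=S_G(M)$.

Let $2^S$ be the flow of nonempty closed subsets of $S$, with the Vietoris topology, and write $p\circ L$ for the action of $\beta G$ on it. This action preserves inclusions, and $pL\subseteq p\circ L$. Fix a minimal left ideal $I$ of $\beta G$ and an idempotent $u\in I$, and put
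\[
L=\overline{uS},\qquad X=\{p\circ L:p\in I\}.
\]
Then $X$ is a minimal flow. For $\alpha$ in the group $uI$ we have $\alpha uS=uS$, so $L\subseteq\alpha\circ L$. Applying $u$ gives $u\circ L\subseteq\alpha\circ L$. Applying $\alpha$ to $L\subseteq\alpha^{-1}\circ L$ gives the reverse inclusion. Thus $u\circ(p\circ L)=u\circ L$ for all $p\in I$, and $X$ is proximal. By Fact \ref{prox}(i), $\pi(L)$ is a singleton. Hence so is each $\pi(p\circ L)$, and $\pi$ induces a continuous $G$-map $X\to X_0$.

It remains to see that $X$ is a VC flow. Let $A\subseteq G$ be definable, and regard it also as a clopen subset of $S$. Let $M'\succ M$ realize all types in $S$. For $g\in G(M)$, the set $gL$ meets $A$ if and only if
\[
\exists b\in G(M')\quad \{h\in G(M):ghb\in A(M')\}\in u.
\]
The relation in $(g,b)$ following the quantifier is externally definable in $M'$. By Fact \ref{shelah}, so is its projection. The trace of this projection on $M$ is externally definable in $M$, hence definable. The conditions ``meets $A$'' generate the clopen algebra of $2^S$. So for each clopen $\mathcal A\subseteq 2^S$ the set $\{g:gL\in\mathcal A\}$ is definable, and its left translates form a VC family. By density, $\overline{GL}$ is a VC flow, and therefore so is its subflow $X$.
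\end{proof}

\begin{Prop}\label{boundary}
Let $M$ be a full $NIP$ structure in which $G$ is not definably amenable. There is a nonempty proper definable subset $C$ of $G$ with the following properties.
\begin{itemize}
\item[(C1)] Every nonempty Boolean combination of left translates of $C$ contains a left translate of $C$.
\item[(C2)] For every $n$ there is a finite $E_n\subseteq G$ such that any $n$ elements of $G$ lie in a single set $eC$ with $e\in E_n$.
\end{itemize}
\end{Prop}
\begin{proof}
Apply Lemma \ref{hyperspace} to $\mathcal M=S_G(M)$. As there is no invariant measure, $X$ is not a point. Let $Y$ be the factor generated by a nonempty proper clopen subset of $X$. The set given by Lemma \ref{contractible} is a proper subset of $Y$ and satisfies the analogue of (C1). It satisfies the analogue of (C2) by Fact \ref{prox}(i) and compactness of $Y^n$.

To obtain a definable set, pull this set back to a clopen subset $\mathcal A$ of $X$, fix $x\in X$, and put $C=\{g:gx\in\mathcal A\}$. Extend $\mathcal A$ to a clopen subset of $2^S$. Since $x\in\overline{GL}$, on each finite set $C$ agrees with a right translate of the definable set $\{g:gL\in\mathcal A\}$. So $C$ is externally definable, hence definable. It inherits the required properties because $Gx$ is dense in $X$.
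\end{proof}

Properties (C1) and (C2) depend only on the theory of $(G,\cdot,C)$. In any model of that theory, let $\mathcal B$ be the Boolean algebra generated by the left translates of $C$, and let $Y_C$ be its Stone space. By (C1) and (C2), $Y_C$ is a minimal proximal VC flow. It is not a point, so it is infinite. Hence, by (C1), $C$ has infinitely many pairwise disjoint translates. From now on all translates are left translates.

\subsection{Open subgroups}

Fix $C$ as above. For nonempty $B\in\mathcal B$ put
\[
N(B)=BB^{-1}=\{g:gB\cap B\neq\emptyset\},\qquad N=N(C).
\]
Then $N(xC)=N^x$. A \emph{basic neighbourhood} is a finite intersection of conjugates of $N$. It is definable and symmetric, and contains $1$. A \emph{neighbourhood} is a set containing a basic neighbourhood. By (C1), each $N(B)$ is a neighbourhood.

\begin{Lemma}\label{topology}
(i) For every neighbourhood $U$ there is a basic neighbourhood $U'$ with $U'U'\subseteq U$.

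(ii) There is $r$ such that every neighbourhood contains an intersection of $r$ conjugates of $N$.
\end{Lemma}
\begin{proof}
(i) We may assume $U=N$. Apply Lemma \ref{cells} to the traces on $C$ of the translates of $C$, obtaining a partition $\mathcal Q$ of $C$. Let $g,h\in\bigcap_{Q\in\mathcal Q}N(Q)$. The set $g^{-1}C$ meets every cell, so it contains some cell $Q$. Choose $q\in Q$ with $hq\in Q$. Then $q$ and $ghq$ both lie in $C$, so $gh\in N$.

(ii) Choose a basic neighbourhood $U_1$ with $U_1U_1U_1\subseteq N$, and $d\geq1$ such that no $d+1$ conjugates of $U_1$ are independent. Choose a basic neighbourhood $U_2$ such that every product of $d+1$ elements of $U_2$ lies in $U_1$. Say that $(x_1,\dots,x_d)$ \emph{dominates} $x$ if $\bigcap_jU_2^{x_j}\subseteq N^x$.

Among any $x_0,\dots,x_d$, one is dominated by the others. If not, pick $e_i\in\bigcap_{j\neq i}U_2^{x_j}\setminus N^{x_i}$, and for $J\subseteq\{0,\dots,d\}$ let $e_J=\prod_{i\in J}e_i$, in increasing order. If $j\notin J$, then $e_J\in U_1^{x_j}$. If $j\in J$, then $e_J\notin U_1^{x_j}$, since otherwise $e_j$ would be a product of three elements of $U_1^{x_j}$. This contradicts the choice of $d$.

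Let $\Phi\subseteq G$ be finite and nonempty. For any probability measure on $\Phi$, sampling $d+1$ independent points shows that some tuple in $\Phi^d$ dominates a set of measure at least $1/(d+1)$. By the minimax theorem, there is a probability measure on $\Phi^d$ for which, for every $x\in\Phi$, the set of tuples dominating $x$ has measure at least $1/(d+1)$. These sets are traces of a uniformly definable family. By the $\varepsilon$-net theorem \cite{HW}, there are $r_0$ tuples meeting all of them, where $r_0$ does not depend on $\Phi$. So $\bigcap_{x\in\Phi}N^x$ contains an intersection of $r_0d$ conjugates of $U_2$.
\end{proof}

For subgroups $H,K$ we write $H\lesssim K$ if $[H:H\cap K]$ is finite. Part (c) of the next proposition is a uniform way of saying that infinite definable subgroups are not discrete.

\begin{Prop}\label{gap}
Suppose $T$ is countable, and $G$ has finite dp-rank and is not definably amenable. There is a countable external expansion $T_1$ of $T$ which names a set $C$ as in Proposition \ref{boundary}, a finite set $F\subseteq G$, and subgroups $O\leq V\leq G$, such that the following hold in every model of every external expansion of $T_1$.
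\begin{itemize}
\item[(a)] $O$ is a neighbourhood.
\item[(b)] If $B$ is a translate of $C$ and $zF\subseteq B$, then $V^z\subseteq N(B)$.
\item[(c)] If $H$ is a definable subgroup, $x\in G$ and $H\cap V^x\lesssim O^x$, then $H\lesssim O^x$.
\end{itemize}
\end{Prop}
\begin{proof}
Let $M_0$ be the Shelah expansion of a model of $T$, and choose $C$ there. Apply Lemma \ref{cells} to the translates of $C$, with $m=|E_1|$, obtaining a partition $\mathcal Q$ of $G$. Let $F$ contain one point from each cell. The defining property of $\mathcal Q$ persists in elementary extensions.

Take a sufficiently saturated $M_1\succ M_0$ and put
\[
V=\bigcap_{x\in G(M_0)}N^x(M_1).
\]
By Lemma \ref{topology}(i), this is a subgroup. By Lemma \ref{topology}(ii), it is a directed intersection of uniformly definable sets, so it is definable in $M_1^{\Sh}$. By the same lemma and saturation, there are $b_1,\dots,b_r\in G(M_1)$ with
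\begin{equation}\label{pin}
N(b_1C)\cap\dots\cap N(b_rC)\subseteq V.
\end{equation}
Also $V\subseteq N(Q)$ for all $Q\in\mathcal Q$. A translate of $C$ containing $F$ contains a cell, and (b) follows.

For $Q\in\mathcal Q$ put $P_Q=\{g:gQ\subseteq C\}$. For any $g$, the sets $g^{-1}eC$ with $e\in E_1$ cover $G$, so one of them contains a cell. Thus the finitely many sets $eP_Q$ cover $G$. Let $\rho=\dpr(G/V)$, computed in $M_1^{\Sh}$. We can fix $Q$ such that $P=P_Q$ is nonempty and $\dpr(PV/V)=\rho$.

Now take a sufficiently saturated $M_2\succ M_1^{\Sh}$ and put
\[
O=\bigcap_{x\in G(M_1)}N^x(M_2).
\]
As before, $O$ is an externally definable subgroup and a neighbourhood. It is normalized by $G(M_1)$, and $O\leq V$ by (\ref{pin}). In $M_2^{\Sh}$, let $Z$ be the set of points of $PV/V$ fixed by $O$. It contains all $M_1$-points of $PV/V$, and hence the finite patterns witnessing rank $\rho$. So $\dpr(Z)=\dpr(G/V)=\rho$. Let $T_1$ be the theory of a countable reduct of $M_2^{\Sh}$ which includes the language of $T$, all the sets and elements just chosen, and the formulas in these patterns. The equality of ranks holds in $T_1$ and its external expansions, as do (a) and (b).

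For (c) we may assume $x=1$. Let $[H\cap V:H\cap O]=n<\omega$, and consider
\[
f:H/(H\cap O)\times Z^r\longrightarrow(G/V)^r,\qquad
(h,(z_jV)_j)\longmapsto(hb_jz_jV)_j.
\]
It is well defined, because each $b_j$ normalizes $O$ and $O$ fixes $Z$ pointwise. Suppose $(h,(z_jV)_j)$ and $(h',(z'_jV)_j)$ have the same image, where $z_j,z'_j\in P$, and put $e=h'^{-1}h$. Then $eb_jz_jv_j=b_jz'_j$ for some $v_j\in V$. Choose $q_j\in Q$ with $v_jq_j\in Q$. The element
\[
eb_jz_j(v_jq_j)=b_jz'_jq_j
\]
lies in $eb_jC\cap b_jC$. By (\ref{pin}), $e\in H\cap V$. Since the first coordinate and the image determine the other coordinates, the fibres of $f$ have size at most $n$. Fact \ref{rank} gives $\dpr(H/(H\cap O))+r\rho\leq r\rho$. So $H/(H\cap O)$ is finite.
\end{proof}

\section{From non-amenability to a field}

We first show that contraction on the boundary forces contraction inside the group. We then linearize that contraction.

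\subsection{A contracted subgroup}

Keep the hypotheses and notation of Proposition \ref{gap}. Let $M$ be the Shelah expansion of a countable model of $T_1$, and let $\bar M\succ M$ be sufficiently saturated. Until Theorem \ref{contraction}, $G$ means the countable group $G(M)$, translates of $C$ are by elements of $G(M)$, and definable subgroups are evaluated in $\bar M$. For finite $\Phi\subseteq G$ put $V^\Phi=\bigcap_{x\in\Phi}V^x$.

By the Baldwin--Saxl lemma, the finite intersections of $G(\bar M)$-conjugates of $V$ form a uniformly definable family. Let $\mathcal H$ be the definable set of their codes. Conjugation makes $S_{\mathcal H}(M)$ a $G$-flow. We identify a type in this flow with the subgroup $H$ coded by a realization; the conditions considered below depend only on the type.

Call $H$ \emph{large} if $H\not\lesssim O^x$ for some $x\in G$. Put
\[
\mathcal P=\{H\in S_{\mathcal H}(M):H\cap V^x\not\lesssim O^x\text{ for all }x\in G\}.
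\]
This set is closed and invariant, and its members are large. Say that $H$ \emph{displaces} a translate $B$ of $C$ if there are infinitely many pairwise disjoint sets $hB$ with $h\in H$. By Proposition \ref{gap}(b),
\begin{equation}\label{displace}
\text{if $H$ displaces $B$ and $zF\subseteq B$, then $H\not\lesssim V^z$.}
\end{equation}

\begin{Lemma}\label{large}
(i) $V$ is large. If $H$ is large and $y\in G$, then $H\cap V^y$ is large.

(ii) Every large $H$ displaces some translate of $C$.

(iii) The orbit closure of every large $H$ meets $\mathcal P$.
\end{Lemma}
\begin{proof}
(i) Some translate of $C$ contains $F$, and $G(\bar M)$ displaces it. So $V$ has infinite index in $G(\bar M)$. Proposition \ref{gap}(c), applied to $G(\bar M)$, gives $V\not\lesssim O$. For the second statement, if $H\lesssim V^y$ then $H\cap V^y$ has finite index in $H$ and is large. Otherwise $H\cap V^y\not\lesssim O^y$ by Proposition \ref{gap}(c).

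(ii) Suppose $H\not\lesssim O^x$. There are translates $B_1,\dots,B_r$ of $C$ with $\bigcap_lN(B_l)\subseteq O^x$. Take $h_i\in H$, for $i<\omega$, in distinct left cosets of $O^x$. For $i<j$ there is $l$ with $h_iB_l\cap h_jB_l=\emptyset$. Now apply Ramsey's theorem.

(iii) Let $H$ displace $B$, and let $E\subseteq G$ be finite. By (C2) there is $g\in G$ with $gEF\subseteq B$. By (\ref{displace}), $g^{-1}Hg\not\lesssim V^x$ for all $x\in E$. By Proposition \ref{gap}(c), $g^{-1}Hg\cap V^x\not\lesssim O^x$ for all $x\in E$. These are closed conditions, so compactness applies.
\end{proof}

Call a finite set $\Phi\subseteq G$ \emph{irredundant for $H$} if $H\cap V^{\Phi\setminus\{x\}}\not\subseteq V^x$ for every $x\in\Phi$. This is a clopen condition on $H$, and it passes to subsets of $\Phi$. Let $b(H)$ be the largest size of such a set, which is finite by the Baldwin--Saxl lemma. Each set $\{H:b(H)\leq n\}$ is closed and invariant.

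By Lemma \ref{large}, $\mathcal P$ is nonempty. Let $n$ be the least value of $b$ on $\mathcal P$. By Lemma \ref{large}(iii), $b(H)\geq n$ for every large $H$. Fix a minimal subflow $\mathcal M$ of $\{H\in\mathcal P:b(H)\leq n\}$. Its members play the role of root subgroups.

\begin{Lemma}\label{transverse}
For every $H\in\mathcal M$ there are a translate $B$ of $C$ and $m<\omega$ such that
\begin{equation}\label{good}
[H\cap V^z:H\cap V^z\cap O]\leq m\quad\text{for all }z\in G\text{ with }zF\subseteq B.
\end{equation}
\end{Lemma}
\begin{proof}
Suppose not. For each finite $\Phi\subseteq G$, the group $H\cap V^\Phi$ is large, so it displaces some $B_\Phi$. Choose $z_\Phi\in G$ with $z_\Phi F\subseteq B_\Phi$ for which the index in (\ref{good}) exceeds $|\Phi|$. By (\ref{displace}),
\[
H\cap V^\Phi\not\subseteq V^{z_\Phi}.
\]
Let $H'$ be a cluster point in $S_{\mathcal H}(M)$ of the net $(H\cap V^{z_\Phi})_\Phi$. Then $H'\not\lesssim O$. So $H'$ is large, and has an irredundant set $\Psi$ of size $n$. For some $\Phi\supseteq\Psi$, the set $\Psi$ is irredundant for $H\cap V^{z_\Phi}$. Since also $H\cap V^\Psi\not\subseteq V^{z_\Phi}$, the set $\Psi\cup\{z_\Phi\}$ has size $n+1$ and is irredundant for $H$. This contradicts $b(H)\leq n$.
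\end{proof}

\begin{Lemma}\label{progression}
For every $l\geq1$ there is $t\in G$ such that $\bigcap_{0\leq i<l}V^{t^i}\not\subseteq V^{t^l}$.
\end{Lemma}
\begin{proof}
For each pair $(B,m)$, condition (\ref{good}) defines a closed subset of $\mathcal M$. There are countably many pairs. By Lemma \ref{transverse} and Baire's theorem, we can fix $B$, $m$ and a nonempty clopen $\mathcal U\subseteq\mathcal M$ on which (\ref{good}) holds.

Take $X$ and a $G$-map $x\mapsto\nu_x\in\Prob(\mathcal M)$ from Lemma \ref{hyperspace}. Finitely many translates of $\mathcal U$ cover $\mathcal M$, so $\nu_x(\mathcal U)>0$ for some $x$. By continuity there are $\varepsilon>0$ and a nonempty clopen $\Omega\subseteq X$ with $\nu_x(\mathcal U)\geq\varepsilon$ for all $x\in\Omega$.

A minimal subflow of $X\times Y_C$ is a proximal VC flow mapping onto both factors. Let $Y$ be its factor generated by the preimages of $\Omega$ and $C$. Regard $F$ as a set of principal ultrafilters in $Y_C$, and lift it to a finite subset of $Y$. Lemma \ref{twosided} then yields $s\in G$ and $x\in X$ with
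\[
s^jF\subseteq B\quad(j\geq1),\qquad s^{-j}x\in\Omega\quad(j\geq0).
\]
Thus $\nu_x(s^j\mathcal U)=\nu_{s^{-j}x}(\mathcal U)\geq\varepsilon$ for all $j\geq0$. Integrating, for every $J$ there is $H\in\mathcal M$ such that $s^{-j}Hs^j\in\mathcal U$ for at least $\varepsilon J$ values of $j\in\{0,\dots,J-1\}$. For large $J$ these values contain an arithmetic progression of length $l+1$, with difference $a\geq1$, say. Put $t=s^a$. Replacing $H$ by a conjugate, we have $t^{-i}Ht^i\in\mathcal U$ for $0\leq i\leq l$.

Put $H_j=H\cap V^{t^j}$. Applying (\ref{good}) to $t^{-i}Ht^i$ and $z=t^{j-i}$, and conjugating back, gives
\[
H_j\lesssim O^{t^i}\qquad(0\leq i<j\leq l).
\]
Hence $K=H\cap\bigcap_{0\leq i<l}V^{t^i}$ has finite index in $H_{l-1}$. If $K\subseteq V^{t^l}$, then $K\subseteq H_l\lesssim O^{t^{l-1}}$, and so $H_{l-1}\lesssim O^{t^{l-1}}$. This contradicts $H\in\mathcal P$.
\end{proof}

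\begin{Theorem}\label{contraction}
Let $G$ be a group of finite dp-rank, definable in an $NIP$ theory $T$, which is not definably amenable. In a model of some external expansion of $T$ there are a definable subgroup $W\leq G$ and $t\in G$ with $W^t\subsetneq W$.
\end{Theorem}
\begin{proof}
Suppose first that $T$ is countable, and use the notation above. Conjugating in Lemma \ref{progression}, for every $l$ there is $t$ with $\bigcap_{1\leq i\leq l}V^{t^{-i}}\not\subseteq V$. By saturation there is $t\in G(\bar M)$ with $\bigcap_{i\geq1}V^{t^{-i}}\not\subseteq V$. The subgroup $W=\bigcap_{i\geq0}V^{t^{-i}}$ is definable in $\bar M^{\Sh}$, and $W\subsetneq W^{t^{-1}}$.

In general, by compactness the absence of an invariant measure is witnessed by finitely many definable sets and translations. So $G$ is not definably amenable in some countable reduct $T_0$. Let $T_0'$ be an external expansion of $T_0$ as in the conclusion, with new symbols outside the language of $T$. By Robinson's joint consistency theorem $T\cup T_0'$ is consistent, and any completion of it is a suitable external expansion of $T$.
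\end{proof}

\subsection{The field}

In this subsection $G$ is any group of finite dp-rank definable in an $NIP$ structure, and $t\in G$. For a definable subgroup $X$ with $X^t\subsetneq X$, put
\[
X_n=X^{t^n}\ \ (n\in\z),\qquad X_{-\infty}=\bigcup_nX_n,\qquad X_\infty=\bigcap_nX_n,
\]
\[
D(X)=\{d\in Z(C_G(t)):X_n\subseteq X^d\subseteq X_{-n}\text{ for some }n\geq0\}.
\]
Then $D(X)$ is an abelian group which contains $t$ and normalizes $X_{-\infty}$ and $X_\infty$. All three groups are definable in the Shelah expansion.

The following lemma finds elements which behave like scalars close to $1$.

\begin{Lemma}\label{scalars}
For arbitrarily large $m$ there is $d\in D(X)$, normalizing $X$, such that $dxd^{-1}\in xX_m$ for all $x\in X$, but $dxd^{-1}\notin xX_{m+1}$ for some $x\in X$.
\end{Lemma}
\begin{proof}
Work in the Shelah expansion, and suppose the statement fails for every $m\geq m_0$, where $m_0\geq1$. Put $D=D(X)$, and let $D_0$ be the normalizer of $X$ in $D$. Let $\Lambda$ be the coset space $X_{-\infty}/X_\infty$. We call $xX_j/X_\infty$ a \emph{ball of level $j$}, and give $\Lambda$ the topology generated by the balls. The group $\Gamma=X_{-\infty}\rtimes D$ acts on $\Lambda$ by homeomorphisms, the first factor by translation and the second by conjugation. Its normal subgroup $\Gamma_0=X_{-\infty}\rtimes D_0$ permutes the balls of each level.

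Let $\Fix(g,i)$ be the set of $\lambda\in\Lambda$ such that $\lambda$ and $g\lambda$ lie in the same ball of level $i$. These sets are clopen, and they are uniformly definable from $g\in\Gamma$ and $t^i$.

There is a finite nonempty family $\mathfrak B$ of balls of a common level $j$ such that each $\Fix(g,i)$ cuts fewer than half of them. Otherwise, starting from one ball, repeatedly choose a set $\Fix(g,i)$ which cuts at least half of the current balls. Replace each cut ball by two subballs, one inside that set and one outside, and each other ball by one subball, all of a common level. After $n$ steps the chosen sets determine at least $(3/2)^n$ atoms, contrary to the Sauer--Shelah lemma.

\medskip\noindent\emph{Claim 1.} If $d\in D$ and $d\beta\cap\beta\neq\emptyset$ for all $\beta\in\mathfrak B$, then $d\in D_0$.

\noindent\emph{Proof of claim.} The set $\Fix(d,j)$ meets every $\beta\in\mathfrak B$, so it contains one. For this ball $d\beta\subseteq\beta$, whence $X_j^d\subseteq X_j$. The same argument applies to $d^{-1}$. Since $d$ commutes with $t$, it normalizes $X$.

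\medskip\noindent\emph{Claim 2.} There is a finite family $\mathfrak B'$ of balls such that any element of $\Gamma_0$ which stabilizes each of them stabilizes each ball of level $m_0$ in $X/X_\infty$.

\noindent\emph{Proof of claim.} Choose a ball $\beta'\subseteq\beta$ of level $j+m_0$ for each $\beta\in\mathfrak B$. Let $S\leq\Gamma_0$ be the subgroup stabilizing every $\beta'$, and let $S_\beta\leq S$ be the subgroup stabilizing every ball of level $j+m_0$ in $\beta$. For $g\in S$, the set $\Fix(g,j+m_0)$ meets every $\beta$. So $g\in S_\beta$ for more than half of the balls $\beta$.

Suppose that every $S_\beta$ is proper, and choose $g_\beta\in S\setminus S_\beta$. Form the product of the $g_\beta$ in a fixed order, omitting each factor independently with probability $1/2$. For a given $\beta$, condition on all choices except that for the last $g_\gamma$ in the list which is outside $S_\beta$. At most one of the two resulting products is in $S_\beta$. Taking expectations, some product lies in $S_\beta$ for at most half of the balls, a contradiction.

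So $S_\beta=S$ for some $\beta$. A translation followed by $t^{-j}$ takes this ball to $X/X_\infty$, lowers levels by $j$, and normalizes $\Gamma_0$. Let $\mathfrak B'$ consist of the images of the chosen subballs. This proves the claim.

\medskip
Put $\mathfrak C=\mathfrak B\cup\mathfrak B'$, and suppose $d\in D$ satisfies $d\beta\cap\beta\neq\emptyset$ for all $\beta\in\mathfrak C$. By Claim 1, $d\in D_0$, so $d$ stabilizes these balls. By Claim 2, $dxd^{-1}\in xX_{m_0}$ for all $x\in X$. By our assumption and induction, the same holds for every $m\geq m_0$. So $d$ acts trivially on $X/X_\infty$. As it commutes with $t$, it acts trivially on $\Lambda$.

Let $\Delta$ be the image of $\{d\in D:X^d\subseteq X\}$ modulo the kernel of the action on $\Lambda$. It is definable, and it is infinite because the positive powers of $t$ act differently. Choose $n$ such that $X_{-n}/X_\infty$ contains all the balls in $\mathfrak C$. The previous paragraph shows that
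\[
\Delta\times\prod_{\beta\in\mathfrak C}\beta\longrightarrow(X_{-n}/X_\infty)^{\mathfrak C},\qquad
(d,(\lambda_\beta)_\beta)\longmapsto(d\lambda_\beta)_\beta
\]
is injective. All balls are in definable bijection, so they have the same finite dp-rank. This contradicts Fact \ref{rank}.
\end{proof}

We apply this twice: once to make the filtration normal, and once to find a centre.

\begin{Lemma}\label{abelian}
Suppose $W$ is a definable subgroup with $W^t\subsetneq W$. In a model of some external expansion there are a definable abelian section $A$ of $G$, a definable abelian subgroup $D\ni t$ acting on $A$ by conjugation, and a definable subgroup $B\leq A$ such that, in module notation,
\[
tB\subsetneq B,\qquad\bigcup_{n\in\z}t^nB=A,\qquad\bigcap_{n\in\z}t^nB=0.
\]
\end{Lemma}
\begin{proof}
Take $m,d,x$ from Lemma \ref{scalars} for $W$, and put $c=x^{-1}dxd^{-1}$, so that $c\in W_m\setminus W_{m+1}$. For $y\in W$, conjugation by $d$ fixes both $yW_m$ and $xyW_m$. Hence $xcyW_m=xyW_m$, that is, $y^{-1}cy\in W_m$. Conjugating by $t^{-m}$ gives an element of $W\setminus W_1$ all of whose $W_{-m}$-conjugates lie in $W$.

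This holds for arbitrarily large $m$. So in an $\aleph_1$-saturated elementary extension, the subgroup
\[
U=\bigcap_{y\in W_{-\infty}}W^y
\]
is not contained in $W_1$. It is externally definable, and we name it. Now $U_n=\bigcap_{y\in W_{-\infty}}W_n^y$. Thus $U_1\subsetneq U$, and every $U_n$ is normal in $W_{-\infty}$, hence in $U_{-\infty}$.

Next take $m,d,x$ from Lemma \ref{scalars} for $U$. Since $d$ commutes with $t$, it centralizes $U_n/U_{n+m}$ for every $n$. Since $x$ normalizes every $U_n$, the element $x^{-1}dxd^{-1}\in U_m\setminus U_{m+1}$ also centralizes all these quotients. Conjugating by $t^{-m}$ gives $c\in U\setminus U_1$ with $[c,U_n]\subseteq U_{n+m}$ for all $n$. In a further $\aleph_1$-saturated extension there is therefore $c\in U\setminus U_1$ with $[c,U_{-n}]\subseteq U_n$ for all $n\geq0$.

In the Shelah expansion of this last structure, let $A$ be the centre of $U_{-\infty}/U_\infty$, let $B=A\cap(U/U_\infty)$, and let $D=D(U)$. The image of $c$ lies in $B\setminus tB$. The other two conditions hold by construction.
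\end{proof}

The remaining step is a version of Zilber's field theorem. A minimal prime ideal takes the place of a minimal submodule.

\begin{Theorem}\label{field}
Let $G$ be a group of finite dp-rank definable in an $NIP$ theory. Suppose some definable subgroup of $G$ is conjugate to a proper subgroup of itself. Then some external expansion interprets a field $K$ of finite dp-rank with a definable subset $\Sigma$ such that $(K,+,\cdot,\Sigma)$ is unstable.
\end{Theorem}
\begin{proof}
Take $A,B,D,t$ from Lemma \ref{abelian}, in a structure $M$. Fix a nonzero $a\in A$, and let $R$ be the quotient of the commutative ring $\z[D]$ by the annihilator of $a$. Identify $R$ with the submodule of $A$ generated by $a$. Let $R_n$ be the set of sums of at most $n$ elements $\pm da$ with $d\in D$. Each $R_n$ is a definable subset of $A$, and the ring operations restricted to $R_n$ are definable.

Put $D^+=\{d\in D:dB\subseteq B\}$. If $r$ lies in the subring of $\z[D]$ generated by $D^+$, then $1-tr$ is injective on $A$. Indeed, if $x=trx$ and $x\in t^nB$, then $x\in t^{n+1}B$, and by induction $x=0$. So the image of $1-tr$ is not a zero divisor in $R$. Fix a minimal prime ideal $\fp$ of $R$. Its elements are zero divisors, so $1-tr\notin\fp$. It follows that
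\begin{equation}\label{order}
t^i\text{ lies in the image of }D^+\text{ in }R/\fp\quad\Longleftrightarrow\quad i\geq0.
\end{equation}
In particular the powers of $t$ are distinct in $R/\fp$.

\medskip\noindent\emph{Claim.} Each set $\fp\cap R_n$ is externally definable.

\noindent\emph{Proof of claim.} Let $\varphi_n(r,y)$, for $r,y\in A$, say that there is an expression $r=\sum\pm d_ia$ with at most $n$ terms such that $\sum\pm d_iy=0$. For $r\in R_n$ and $y\in R$, it holds exactly when $ry=0$ in $R$.

Let $J$ be an ideal generated by finitely many elements of $\fp$. As $\fp$ is minimal, $JR_\fp$ is nilpotent. Take the largest $j\geq0$ with $J^jR_\fp\neq0$, and $y_0\in J^j$ with nonzero image in $R_\fp$. For some $s\notin\fp$, the element $y=sy_0$ satisfies $Jy=0$. No element outside $\fp$ annihilates $y$. So on every finite subset of $R_n$, membership in $\fp$ agrees with an instance of $\varphi_n$. This proves the claim.

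\medskip
Work now in $M^{\Sh}$. By the claim, the image $S_n$ of $R_n$ in the domain $R/\fp$ is a definable set, and $1\leq\dpr(S_n)\leq\dpr(A)$ for $n\geq1$. Choose $n$ for which this rank is largest. Let $r,s\in R/\fp$ with $s\neq0$. The map $(x,y)\mapsto rx+sy$ sends $S_n^2$ definably into some $S_{n'}$. By Fact \ref{rank} it is not injective. Hence $r(x-x')=s(y'-y)$ for two distinct pairs, and necessarily $x\neq x'$. Thus
\[
\frac rs=\frac{y'-y}{x-x'}.
\]
So the fraction field $K$ of $R/\fp$ is a quotient of $S_{2n}\times(S_{2n}\setminus\{0\})$. Equality of fractions and the field operations are definable by clearing denominators. Therefore $K$ is interpretable and has finite dp-rank.

Let $\Sigma$ be the image of $D^+$ in $K$. By (\ref{order}), $t^i\in t^j\Sigma$ if and only if $i\geq j$. So $(K,+,\cdot,\Sigma)$ is unstable.
\end{proof}

\section{Valued fields and $SL(2)$}

Johnson's work on fields of finite dp-rank now takes us back to $SL(2)$ acting on a projective line.

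\begin{Fact}[{\cite[Theorems 1.1 and 1.5]{JohnsonVI}}]\label{johnson}
An unstable expansion of a field of finite dp-rank has a definable V-topology. A valued field of finite dp-rank is henselian.
\end{Fact}

\begin{Theorem}\label{equivalence}
For an $NIP$ theory $T$, the following are equivalent. In each statement $M$ ranges over the models of $T$.
\begin{itemize}
\item[(i)] Some $M^{\Sh}$ interprets a group of finite dp-rank which is not definably amenable.
\item[(ii)] Some $M^{\Sh}$ interprets a group of finite dp-rank with a definable subgroup conjugate to a proper subgroup of itself.
\item[(iii)] Some $M^{\Sh}$ interprets a field of finite dp-rank which is unstable in its induced structure.
\item[(iv)] Some $M^{\Sh}$ interprets a nontrivially valued henselian field of finite dp-rank.
\end{itemize}
\end{Theorem}
\begin{proof}
Every model of an iterated external expansion of $T$ is a reduct of some $M^{\Sh}$. So Theorem \ref{contraction} gives (i)$\Rightarrow$(ii), and Theorem \ref{field} gives (ii)$\Rightarrow$(iii).

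Assume (iii), with field $K$. By Fact \ref{johnson}, $K$ has a definable V-topology. Let $U$ be a definable bounded neighbourhood of $0$. In a suitable saturated extension $K^*$, the directed union $\bigcup_{c\in K^\times}cU(K^*)$ is a proper valuation ring \cite[Section 2]{JohnsonVI}. It is externally definable, so naming it preserves dp-rank, and it is henselian by Fact \ref{johnson}. This gives (iv).

Assume (iv), with field $K$ and valuation ring $\mathcal O$. An invariant measure on $SL(2,K)$ would push forward to one on $\mathbb P^1(K)$. The set $\mathcal O$ has infinitely many disjoint additive translates, so it would be null. But $\mathcal O$ and its image under $x\mapsto-1/x$ cover $\mathbb P^1(K)$. So $SL(2,K)$ witnesses (i).
\end{proof}

\begin{Cor}\label{newelski}
Let $G$ be a group of finite dp-rank definable in an $NIP$ theory $T$. Suppose no $M^{\Sh}$, with $M\models T$, interprets a nontrivially valued field. Then $G$ is definably amenable and $G^{00}=G^{000}$. Moreover Newelski's conjecture holds for $G$: for every $M$, the natural map from the Ellis group of $(G(M),S_G(M^{\Sh}))$ to $G/G^{00}$ is an isomorphism.
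\end{Cor}
\begin{proof}
The group is definably amenable by Theorem \ref{equivalence}. The other conclusions hold for all definably amenable $NIP$ groups, by \cite{HP} and \cite{CS}.
\end{proof}

\begin{Question}\label{questions}
Let $G$ be an $NIP$ group which is not definably amenable.

(i) If $G$ has finite dp-rank, does it have a definable section isomorphic to $PSL(2,K)$, with $K$ an infinite field, in some external expansion?

(ii) If $G$ has finite dp-rank, does its original theory interpret an infinite field?

(iii) Does some external expansion interpret an infinite field when the dp-rank of $G$ is infinite?
\end{Question}
\noindent\emph{Explanation.} (i) The groups $A$ and $D$ of Lemma \ref{abelian} correspond to the unipotent radical and the torus of a Borel subgroup. One would need to construct an opposite unipotent group and identify the group that the two generate.

(ii) An expansion is needed to obtain the valuation, as $SL(2,\R)$ shows. It may not be needed for the field. However, Walsberg \cite{Walsberg} has found $NIP$ structures in which an infinite field appears only in the Shelah expansion.

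(iii) Proposition \ref{boundary} and Lemma \ref{topology} use only $NIP$. Finite rank enters through three counting arguments, in Proposition \ref{gap}, Lemma \ref{scalars} and Theorem \ref{field}.

\end{document}
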